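\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{con}[theo]{Conjecture}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{An embedding theorem for sofic groups and groups not finitely embeddable into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Abstract: We prove Higman's embedding theorem within the class of sofic groups: a finitely generated group is a subgroup of a finitely presented sofic group if and only if it is sofic and recursively presented. We use this to construct a finitely presented sofic group that is not finitely embeddable into Hilbert space. This answers the questions of Weinberger and Yu whether all countable groups, or all sofic groups, are finitely embeddable. More generally, we determine which finitely generated sofic groups can be forced to occur in the targets of their finite approximations: exactly those with solvable word problem. The Weinberger--Yu conjecture on the finite part of operator K-theory holds for our example. We do not settle that conjecture in general.

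\section{Introduction}

This paper is about the reach of a method, due to Weinberger and Yu \cite{WY}, for bounding operator K-theory from below in terms of torsion. We show that the method cannot cover all sofic groups. The main step is an embedding theorem for sofic groups.

Let $C^*(G)$ be the maximal $C^*$-algebra of a countable group $G$. An element $g$ of finite order $d$ defines a projection $p_g=\frac1d(g+\cdots+g^d)$.

\begin{con}[\cite{WY}]
If $g_1,\dots,g_n\neq e$ have distinct finite orders, then $[p_{g_1}],\dots,[p_{g_n}]$ are linearly independent over $\Z$ in the cokernel of the assembly map $K_0^G(EG)\to K_0(C^*(G))$.
\end{con}

The conjecture gives lower bounds for the ranks of structure groups of manifolds. Weinberger and Yu approach it through the following notion.

\begin{defi}
Let $F$ be a finite subset of $G$. Call a map $\phi$ from $F$ to a group admissible if $\phi(gh)=\phi(g)\phi(h)$ whenever $g,h,gh\in F$, and $\phi$ preserves the order of each torsion element of $F$. The group $G$ is finitely representable in a family $\mathcal F$ if each finite subset has an admissible map to a member of $\mathcal F$. It is finitely embeddable into Hilbert space if it is finitely representable in the family of groups that embed coarsely into Hilbert space.
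\end{defi}

They prove that Conjecture 1.1 is inherited under finite representability, and deduce it for finitely embeddable groups. These include amenable groups, residually finite groups, and Gromov's monster groups. They ask whether every countable group is finitely embeddable, and whether every sofic group is. Both answers are negative.

\begin{theo}\label{main}
There is a finitely presented sofic group that is not finitely embeddable into Hilbert space.
\end{theo}

An admissible map sees only finitely many relations, so the obstruction must be encoded in a finite presentation. If soficity is not required, one can combine Osajda's groups \cite{O1} with the classical theorems of Higman \cite{Hi} and Boone--Higman \cite{BH}. But Higman's construction uses HNN extensions over non-amenable subgroups, and these give no control of soficity. We replace it by a different construction.

\begin{theo}\label{higman}
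A finitely generated group embeds in a finitely presented sofic group if and only if it is sofic and recursively presented.
\end{theo}

The same statement holds, with the same proof, for any nonempty class of groups closed under subgroups, Cartesian products, and extensions with amenable quotient.

The next result describes what finite representability can force.

\begin{theo}\label{force}
For a finitely generated sofic group $\Gamma$, the following are equivalent:

\noindent (1) $\Gamma$ has solvable word problem;

\noindent (2) there is a finitely presented sofic group $G$ such that every family in which $G$ is finitely representable has a member containing $\Gamma$.
\end{theo}

This is a sofic counterpart of the theorems of B.~H.~Neumann \cite{Ne} and Macintyre \cite{Ma} on algebraically closed groups, and the implication from (2) to (1) comes from Macintyre's theorem. Thus a proof of Conjecture 1.1 for all sofic groups by finite representability must start from a family whose members contain every finitely generated sofic group with solvable word problem.

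Theorem \ref{main} follows by applying Theorem \ref{force} to a residually finite group that has solvable word problem and does not embed coarsely into Hilbert space. We build such a group by adapting Osajda's construction of residually finite non-exact groups \cite{O2}. The obstruction to coarse embedding is a relative Poincar\'e inequality, as in the work of Arzhantseva and Tessera \cite{AT}.

The method of \cite{WY} does not apply to our example, but its conclusion holds.

\begin{theo}\label{bc}
The group in Theorem \ref{main} can be chosen so that the assembly map $K_*^G(\underline EG)\to K_*(C^*(G))$ is an isomorphism. In particular, it satisfies Conjecture 1.1.
\end{theo}

We emphasize that this paper neither proves nor disproves Conjecture 1.1, even for sofic groups. For the reduced group $C^*$-algebra, a counterexample to rational injectivity of the assembly map is given in \cite{OAI}.

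Section 2 contains the proof of the embedding theorem, and Section 3 applies it to finite representability. The example is constructed in Section 4, and its K-theory is treated in Section 5. The Appendix supplies an effective version of a labelling theorem of Osajda.

\section{An embedding theorem for sofic groups}

In this section we prove Theorem \ref{higman}. We first generate the relators of the given group by iterating a fixed word map. We then impose the whole iteration by finitely many relations, using a wreath product. Finally, we replace the acting group by a residually finite one. Storing a sequence of group elements in one element of an unrestricted wreath product is an idea of B.~H.~Neumann and H.~Neumann \cite{NN}. Our use of the Rips construction is related to the fibre products of \cite{BBMS}.

Put $Y=\Z\times\{1,\dots,5\}$ and $o=(0,1)$. The set $Y$ is the union of ten rays, given by $i\geq1$ or $i\leq0$ on each of five lines. Houghton's group $H_{10}$ consists of the permutations of $Y$ that translate each ray outside a finite set. The alternating group $A=A_5$ acts on the second coordinate. Put
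$$H=H_{10}\rtimes A,\qquad t(i,j)=(i+1,j).$$
The group $H$ contains $t$. It is amenable, finitely presented \cite{Br}, and doubly transitive on $Y$. The stabilizer $H_o$ is finitely generated, since it contains a copy of $H_{10}$ with finite index. Let $H'$ be the pointwise stabilizer in $H_{10}$ of the ray $Y_+=\{(n,1):n\geq1\}$. It is a Houghton group on nine rays, so it is finitely generated and transitive on $Y\setminus Y_+$.

For a group $L$, let $L^Y$ be the group of all functions $Y\to L$, and let $L^{(Y)}$ be the subgroup of finitely supported functions. Write $l_y$ for the function with value $l$ at $y$ and $e$ elsewhere. Put $L\wr_YH=L^{(Y)}\rtimes H$, with $hl_yh^{-1}=l_{hy}$. By Cornulier \cite{Co}, a permutational wreath product of finitely presented groups is finitely presented if point stabilizers are finitely generated and there are finitely many orbits on pairs. Hence $L\wr_YH$ is finitely presented whenever $L$ is.

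We next define an auxiliary group. Split each point $(i,j)$ into the two points $(2i,j)$ and $(2i+1,j)$. This gives an injective endomorphism $\varphi$ of $\Gamma\wr_YH$:
$$\varphi(\gamma_{(i,j)})=\gamma_{(2i,j)}\gamma_{(2i+1,j)},\qquad
\varphi(h)(2i+\epsilon,j)=(2i'+\epsilon,j'),$$
where $\epsilon\in\{0,1\}$ and $h(i,j)=(i',j')$. Let $\Lambda(\Gamma)$ be the ascending HNN extension with $ugu^{-1}=\varphi(g)$, and put
$$\Delta(\Gamma)=\Lambda(\Gamma)\wr_YH.$$
We regard $\Gamma$ as a subgroup of $\Lambda(\Gamma)$ by using the copy at $o$.

\begin{lem}\label{delta}
(1) $\Delta(\Gamma)$ contains $\Gamma$. The group $\Delta(1)$ is amenable. The kernel of $\Delta(\Gamma)\to\Delta(1)$ is a directed union of finite powers of $\Gamma$, and embeds in a Cartesian power of $\Gamma$.

\noindent (2) If $\Phi$ is a finitely generated free group, then $\Delta(\Phi)$ is finitely presented.

\noindent (3) Let $\Gamma=\Phi/\langle\!\langle\mathcal W\rangle\!\rangle$ and $y\neq o$. Then $\Delta(\Gamma)$ is obtained from $\Delta(\Phi)$ by making the elements $w_ow_y^{-1}$, $w\in\mathcal W$, central.
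\end{lem}

\begin{proof}
Identify $(i,j)$ with the interval $[i,i+1)\times\{j\}$, and let $u$ act as multiplication by $2$. Then $\Lambda(\Gamma)$ is the semidirect product of the group of compactly supported dyadic step functions $\mathbb R\times\{1,\dots,5\}\to\Gamma$ with $\Lambda(1)$. The latter is an ascending HNN extension of $H$, so it is amenable. This gives (1). Two applications of Cornulier's theorem give (2).

By the standard presentations of wreath products and HNN extensions, the kernel of $\Delta(\Phi)\to\Delta(\Gamma)$ is normally generated by the $w_o$, $w\in\mathcal W$. It therefore suffices to show that $w_o$ dies when $w_ow_y^{-1}$ is made central. The element $w_y$ commutes with the copy of $\Lambda(\Phi)$ at $o$, so $w$ becomes central in the image of that copy. Inside $\Lambda(\Phi)$ we have
$$w=w_{(0,1)},\qquad uwu^{-1}=w_{(0,1)}w_{(1,1)}.$$
Hence $w_{(1,1)}$ dies, and so does its conjugate $w$.
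\end{proof}

A \emph{word map} $L^r\to L^{r'}$ is a map whose coordinates are given by words in the variables and in constants from $L$. We use the convention $[a,b]=aba^{-1}b^{-1}$.

\begin{lem}\label{iterate}
Let $\Gamma$ be finitely generated and recursively presented. There are a finitely presented group $L_0$, word maps $R:L_0^r\to L_0^r$ and $c:L_0^r\to L_0$ taking the identity to the identity, and a sequence $z_{n+1}=R(z_n)$, $n\geq1$, with the following property. The quotient of $L_0$ obtained by making all $c(z_n)$ central is $\Delta(\Gamma)$, and all $c(z_n)$ are trivial in this quotient.
\end{lem}

\begin{proof}
After adding inverses as generators, write $\Gamma=\langle S\mid r_1,r_2,\dots\rangle$ with $S$ finite and $(r_k)$ a computable sequence of positive words. Let $\Phi$ be free on $S$ and put $L_0=\Delta(\Phi)$.

Take a Turing machine that displays the successive symbols of $r_1\#r_2\#\cdots$ on square $0$, each for one time step, with idle periods in between. View it as a cellular automaton of radius one with a quiescent blank state. Encode its states as elements of $A^m$, with the identity as blank. Its configurations $q_n$, $n\geq1$, are finitely supported functions $\Z\to A^m$. We regard $q_n$ as an element of $H^m\subset L_0^m$ by letting the value at $i$ permute $\{i\}\times\{1,\dots,5\}$.

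Every function from a finite power of a finite nonabelian simple group to that group is a word map \cite{MR}. So there is a word map $\rho$ with constants in $A$ such that
$$q_{n+1}=\rho(tq_nt^{-1},q_n,t^{-1}q_nt),\qquad \rho(e,e,e)=e.$$
For $s\in S$, let $\beta_s:A^m\to A$ equal $(1\,2\,3)$ on states that display $s$, and $e$ on the others. Let $\beta_\#$ equal $(1\,4\,5)$ on states that display $\#$, and $e$ on the others. Write these functions as words with constants in $A$. Define word maps on $L_0^m\times L_0$ by
$$R(q,x)=\Bigl(\rho(tqt^{-1},q,t^{-1}qt),\ x\prod_{s\in S}[s_o,\beta_s(q)]\Bigr),\qquad c(q,x)=[x,\beta_\#(q)].$$
Both take the identity to the identity. Start with $z_1=(q_1,e)$, so that $z_n=(q_n,x_n)$.

The commutator $[s_o,\beta_s(q_n)]$ equals $s_os_{(0,2)}^{-1}$ if square $0$ displays $s$ at time $n$, and equals $e$ otherwise. Thus $x_n=w_ow'_{(0,2)}$, where $w$ is the product of the letters displayed before time $n$ and $w'\in\Phi$. At the time of the $k$th symbol $\#$, we get
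$$c(z_n)=w_ow_{(0,4)}^{-1},\qquad w=r_1\cdots r_k.$$
At all other times $c(z_n)=e$. The words $r_1\cdots r_k$ have the same normal closure as the $r_k$. Now apply Lemma \ref{delta}(3).
\end{proof}

\begin{prop}\label{fp}
Let $\Gamma$ be finitely generated and recursively presented. Put $L=\Delta(\Gamma)$, $B=L^{(Y)}$ and $W=L^Y\rtimes H$. There are a finitely presented group $Q$ and a homomorphism $\pi:Q\to W$ such that $B\rtimes Q$ is finitely presented, where $Q$ acts by conjugation through $\pi$.
\end{prop}

\begin{proof}
Use the data of Lemma \ref{iterate}. Let $\mathcal K\subset L_0$ be the finite set of constants occurring in $R$ and $c$. To define $Q$, add to $H$ generators $\bar k$ for $k\in\mathcal K$, and two $r$-tuples of generators $\delta$ and $\zeta$. Impose the following relations, read coordinatewise:

\noindent (a) $\bar k$ commutes with $H$, $\delta$ commutes with $H_o$, and $\zeta$ commutes with $H'$;

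\noindent (b) $t^{-1}\zeta t=R(\zeta)\delta$ and $c(\zeta)=e$, with each constant $k$ replaced by $\bar k$.

\noindent This is a finite presentation. Associate functions on $Y$ to the new generators:
$$\bar k(y)=k,\qquad \delta(o)=z_1,\qquad \zeta(n,1)=z_n\quad(n\geq1),$$
and let $\delta$ and $\zeta$ be trivial at all other points. These functions satisfy (a) and the first relation in (b). After projection from $L_0$ to $L$, they also satisfy $c(\zeta)=e$. This defines $\pi$.

Let $P$ be the quotient of $(L_0\wr_YH)*_HQ$ by finitely many further relations, which we now describe. Say that an element $g$ \emph{acts at $y$ as $a\in L_0$} if
$$gl_yg^{-1}=(ala^{-1})_y\quad\hbox{for all }l\in L_0.$$
This amounts to finitely many relations, since $L_0$ is finitely generated. Fix $y_1\neq o$. We require that $\bar k$ act at $o$ as $k$, that $\delta$ act at $o$ as $z_1$ and at $y_1$ as $e$, and that $\zeta$ act at $o$ as $e$. Then $P$ is finitely presented, and there is a natural surjection $P\to B\rtimes Q$.

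We claim that, in $P$, each of $\bar k,\delta,\zeta$ acts at every $y$ as the value at $y$ of its function. If $g$ acts at $y$ as $a$ and $h\in H$, then $hgh^{-1}$ acts at $hy$ as $a$. So (a) and transitivity prove the claim for $\bar k$, for $\delta$, and for $\zeta$ outside $Y_+$. At a fixed point, the relation ``acts as'' respects products and inverses. Suppose the claim holds for $\zeta$ at $(n,1)$, where $n\geq0$. By (b), $t^{-1}\zeta t$ acts there as
$$R(\zeta(n,1))\,\delta(n,1)=z_{n+1}.$$
Hence $\zeta$ acts at $(n+1,1)$ as $z_{n+1}$. The claim follows by induction.

The element $c(\zeta)=e$ therefore acts at $(n,1)$ as $c(z_n)$. In other words, $c(z_n)$ is central in the image of the copy of $L_0$ at $(n,1)$. Conjugating by $H$ gives the same for every copy. By Lemma \ref{iterate}, the map $L_0^{(Y)}\to P$ factors through $B$. The claim shows that the resulting map $B\to P$ is $Q$-equivariant. We obtain a homomorphism $B\rtimes Q\to P$, and it is inverse to the natural surjection on generators.
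\end{proof}

We have no control over the soficity of $Q$. The next lemma removes this difficulty.

\begin{lem}\label{rips}
Suppose $Q$ and $B\rtimes Q$ are finitely presented. There is a surjection $\widetilde Q\to Q$ such that $\widetilde Q$ is torsion free, residually finite and a-T-menable, and $B\rtimes\widetilde Q$ is finitely presented.
\end{lem}

\begin{proof}
Wise's version \cite{W1} of the Rips construction \cite{Ri} gives a surjection onto $Q$ with finitely generated kernel $N$, from a finitely presented, torsion free, residually finite $C'(1/6)$ group $\widetilde Q$. Such a group acts properly on a CAT(0) cube complex \cite{W2}, so it is a-T-menable.

Choose a finite set $X\subset B$ that generates $B\rtimes Q$ together with $Q$. The free $Q$-group on $X$ is the kernel of $\Phi(X)*Q\to Q$, where $\Phi(X)$ is free on $X$. Since $B\rtimes Q$ is finitely presented, the kernel of $\Phi(X)*Q\to B\rtimes Q$ is normally generated by finitely many elements. These lie in the free $Q$-group. Thus $B$ is finitely presented as a $Q$-group.

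Now take the free $\widetilde Q$-group on $X$, and impose $n\cdot x=x$ for $x\in X$ and $n$ in a finite generating set of $N$. Since $N$ is normal, it then fixes all translates of $X$. The result is the free $Q$-group on $X$. So $B$ is finitely presented as a $\widetilde Q$-group, and $B\rtimes\widetilde Q$ is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higman}]
A finitely generated subgroup of a finitely presented sofic group is sofic and recursively presented. Conversely, let $\Gamma$ have these two properties. Proposition \ref{fp} and Lemma \ref{rips} give a finitely presented group containing $\Gamma$:
\begin{equation}\label{G}
G(\Gamma)=\Delta(\Gamma)^{(Y)}\rtimes\widetilde Q.
\end{equation}
Let $\widetilde\pi$ be the composite $\widetilde Q\to Q\to W$. Then $(b,q)\mapsto(b\,\widetilde\pi(q),q)$ is an injective homomorphism
$$G(\Gamma)\longrightarrow\bigl(\Delta(\Gamma)^Y\rtimes H\bigr)\times\widetilde Q.$$
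Soficity passes to subgroups, Cartesian products, and extensions with amenable quotient \cite{ES}. So the first factor is sofic by Lemma \ref{delta}(1). The second is a subgroup of a product of finite groups. Hence $G(\Gamma)$ is sofic.
\end{proof}

\section{Applications to finite representability}

In this section we prove Theorem \ref{force}. The point is to make the survival of a single torsion element imply the survival of all of $\Gamma$.

\begin{lem}\label{partial}
Let $G$ be finitely presented and let $g\neq e$ have finite order. If $G$ is finitely representable in $\mathcal F$, then there is a homomorphism $\psi$ from $G$ to a member of $\mathcal F$ with $\psi(g)\neq e$.
\end{lem}

\begin{proof}
Let $F$ consist of $e$, the generators and their inverses, and the elements represented by all prefixes of the relators and of a word for $g$. The values of an admissible map $\phi$ on the generators satisfy the relators. They define a homomorphism $\psi$ with $\psi(g)=\phi(g)$, and this element has the same order as $g$.
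\end{proof}

\begin{proof}[Proof of Theorem \ref{force}]
Assume (1), and put $\Gamma^+=A^{(\Gamma)}\rtimes\Gamma$. This group is finitely generated and has solvable word problem. It is sofic, because a wreath product of sofic groups is sofic \cite{HS}.

Every nontrivial normal subgroup $N$ of $\Gamma^+$ contains $A^{(\Gamma)}$. Indeed, $A^{(\Gamma)}$ has trivial centralizer, so it meets $N$ nontrivially. As $A$ is nonabelian simple, $N$ contains one factor, and hence all of them.

Let $G=G(\Gamma^+)$ be the finitely presented sofic group in (\ref{G}), and let $g\in A^{(\Gamma)}$ be an involution. If $G$ is finitely representable in $\mathcal F$, take $\psi$ from Lemma \ref{partial}. The normal subgroup $\Gamma^+\cap\ker\psi$ of $\Gamma^+$ does not contain $g$, so it is trivial. This proves (2).

If $\Gamma$ has unsolvable word problem, then by Macintyre \cite{Ma} there is a countable existentially closed group $M$ that does not contain $\Gamma$. For any group $G$ and finite $F\subset G$, admissibility of a map $F\to M$ is a finite system of equations and inequations. It has a solution in $M\times G$, and therefore in $M$. Thus every countable group is finitely representable in $\{M\}$, and (2) fails.
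\end{proof}

\section{Groups not finitely embeddable into Hilbert space}

In this section we construct the group to which Theorem \ref{force} will be applied.

\begin{theo}\label{rf}
There is a finitely generated residually finite group $\Gamma$ with solvable word problem that does not embed coarsely into Hilbert space. It is the direct limit of a sequence of surjections between a-T-menable groups.
\end{theo}

Let $a=\bigl(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\bigr)$ and $b=\bigl(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\bigr)$. They freely generate a group $\Sigma$. We view a $\Sigma$-set as a $4$-regular graph with oriented edges $x\to ax$ and $x\to bx$. For a vector in a unitary representation of $\Sigma$, put
$$\mathcal E(v)=\|av-v\|^2+\|bv-v\|^2.$$
For primes $p\geq5$, the group $\Sigma$ maps onto $C_p=SL_2(\mathbb F_p)$. We use three classical facts, due to Margulis, Selberg and Frobenius respectively; see \cite{Lu}. The girth of $C_p$ is at least a constant times $\log p$. There is $\kappa>0$, independent of $p$, such that $\mathcal E(v)\geq\kappa\|v\|^2$ in every unitary representation of $C_p$ without invariant vectors. Every nontrivial irreducible representation of $C_p$ has dimension at least $(p-1)/2$.

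The graph $X$ in the next lemma need not be an expander. The proof is a form of the familiar argument from large minimal dimension of representations.

\begin{lem}\label{gap}
Let $X$ be a finite transitive $\Sigma$-set and let $p>4|X|$ be prime. Then $X\times C_p$, with the diagonal action, is connected. Every map $f$ from this graph to a Hilbert space with Lipschitz constant $D$ satisfies
$$\frac1{|X||C_p|^2}\sum_{x\in X}\sum_{g,h\in C_p}\|f(x,g)-f(x,h)\|^2\leq\frac{16D^2}{\kappa}.$$
\end{lem}

\begin{proof}
Let $V$ be a nontrivial irreducible representation of $C_p$. Regard $v\in\ell^2(X)\otimes V$ as a Hilbert--Schmidt operator $\ell^2(X)\to V$, and put $w=(vv^*)^{1/2}$. Then $\|w\|_2=\|v\|_2$. The inequality $\|\,|T|-|T'|\,\|_2\leq\sqrt2\,\|T-T'\|_2$ of \cite{AY} gives $\mathcal E(w)\leq2\mathcal E(v)$ for the conjugation action on $\mathrm{End}(V)$. Since $w$ has rank at most $|X|$, its component along the scalars has squared norm
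$$\frac{(\mathrm{tr}\,w)^2}{\dim V}\leq\frac{|X|}{\dim V}\|w\|_2^2\leq\frac12\|w\|_2^2.$$
The scalars are the only invariant vectors in $\mathrm{End}(V)$. Hence $\mathcal E(v)\geq\frac\kappa4\|v\|^2$.

It follows that $\mathcal E(f)\geq\frac\kappa4\|f-\bar f\|^2$, where $\bar f$ is the average of $f$ over the second variable. In particular, an invariant function depends only on $x$, and so is constant. This proves connectedness. With the normalized counting measure, $\mathcal E(f)\leq2D^2$ and the left side of the asserted inequality equals $2\|f-\bar f\|^2$.
\end{proof}

Label the oriented edges of a graph by a finite set $S$. A path then has a label, which is a word in $S^{\pm1}$. The following is an effective form of Osajda's labelling theorem \cite{O1}. It is proved in the Appendix.

\begin{lem}\label{label}
There are a finite set $S$ and computable sequences of $S$-labelled graphs $Z_k=C_{p_k}$ and integers $1\leq\ell_1<\ell_2<\cdots$ such that:

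\noindent (1) $\mathrm{girth}(Z_k)>6\ell_k$, and reduced paths have reduced labels;

\noindent (2) the label of a reduced path of length $\ell_k$ in $Z_k$ is not the label of any other path in $\bigsqcup_jZ_j$.
\end{lem}

Let $\Theta_j$ be any connected regular covers of the $Z_j$, with the lifted labels. Let $\Gamma_k$ be the group generated by $S$ whose relators are the labels of the closed paths in $\Theta_1,\dots,\Theta_k$. Let $\Gamma=\varinjlim\Gamma_k$.

Recall that a \emph{piece} is a reduced path whose label also occurs on a path not related to it by a label-preserving automorphism. By Lemma \ref{label}, pieces in $\Theta_j$ have length less than $\ell_j$. So these presentations satisfy the graphical small cancellation condition $Gr'(1/6)$. We use the following consequences of that condition.

\noindent (S1) Each component embeds isometrically in the Cayley graph \cite[Lemma 2.15]{GS}.

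\noindent (S2) Each trivial word has a van Kampen diagram whose faces are labelled by simple closed paths and whose interior arcs are pieces \cite[Lemma 2.13]{Gr}.

\noindent (S3) If the defining graph is finite, the group is hyperbolic \cite{Gr}.

\begin{lem}\label{malnormal}
If $\Theta_1,\dots,\Theta_{k-1}$ are finite, then $P_k=\pi_1(Z_k)$ embeds in $\Gamma_{k-1}$ as a malnormal quasiconvex subgroup.
\end{lem}

\begin{proof}
Adding the universal cover $T$ of $Z_k$ to the defining graph does not change $\Gamma_{k-1}$. By (S1), $T$ embeds isometrically in the Cayley graph, with its base point at $e$. The group $P_k$ acts freely and cocompactly on $T$. So it embeds and is quasiconvex.

Suppose $e\neq h\in P_k\cap gP_kg^{-1}$. Let $\alpha$ be the geodesic in $T$ from $e$ to $h^n$, and let $\beta$ be the geodesic in $gT$ from $g$ to $h^ng$. Join their endpoints by two short sides of length $|g|$. Fill this quadrilateral by a diagram as in (S2), and suppress vertices of degree two other than the four corners.

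Consider a face coming from $\Theta_j$ that has no edge on a short side. Its arcs have length less than $\ell_j$. For interior arcs this is (S2). For arcs on $\alpha$ or $\beta$ it is Lemma \ref{label}(2), since $j<k$. So this face has at least seven arcs. Euler's formula, with the outer face included, reads
$$\sum_{\text{faces }f}(6-\deg f)+\sum_{\text{vertices }v}(6-2\deg v)=12.$$
Only corners contribute positively to the second sum, which is thus at most $16$. All but $2|g|+1$ terms of the first sum are at most $-1$. Hence the number of faces is bounded independently of $n$. Their perimeters are bounded as well.

An edge of $\alpha$ lying on no face is traversed twice by the boundary path, and $\alpha$ does not repeat edges. So all but a bounded number of edges of $\alpha$ belong to $\beta$. For large $n$, the intersection $T\cap gT$ therefore contains a reduced path $\gamma$ of length $\ell_k$. The paths $\gamma$ and $g^{-1}\gamma$ in $T$ have the same label. By Lemma \ref{label}(2), they differ by an element of $P_k$. Thus $g\in P_k$.
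\end{proof}

We also need Wise's malnormal special quotient theorem \cite{W3,AGM}. It says the following. Let $P$ be a malnormal quasiconvex subgroup of a hyperbolic, virtually compact special group $K$. Then $P$ has a finite index subgroup $\dot P$ such that $K/\langle\!\langle N\rangle\!\rangle$ is virtually compact special for every finite index normal subgroup $N$ of $P$ contained in $\dot P$. Virtually compact special groups are residually finite \cite{HW}. They are also a-T-menable, since a finite index subgroup acts properly on a CAT(0) cube complex.

\begin{proof}[Proof of Theorem \ref{rf}]
Start with the free group $\Gamma_0$. We choose finite regular covers $\Theta_k$ and finite quotients $Q_k$ of $\Gamma_k$ inductively, so that:

\noindent (1) $\Gamma_k$ is virtually compact special;

\noindent (2) the maps to $Q_1,\dots,Q_{k-1}$ factor through $\Gamma_k$, and $\Gamma_k\to Q_k$ is injective on the ball of radius $k$;

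\noindent (3) $\Theta_k=X_k\times C_{q_k}$, where $X_k$ is a finite connected regular cover of $Z_k$ and $q_k>4|X_k|$ is prime.

\noindent By (S3) and Lemma \ref{malnormal}, Wise's theorem applies to $P_k\subset\Gamma_{k-1}$. Choose $X_k$ so that its fundamental group lies in $\dot P_k$ and dies in $Q_1,\dots,Q_{k-1}$. Define $\Theta_k$ by (3). It is connected by Lemma \ref{gap}. Its fundamental group is the intersection of $\pi_1(X_k)$ with the kernel of $\Sigma\to C_{q_k}$, so it is normal in $P_k$. This gives (1). Residual finiteness of $\Gamma_k$ then gives $Q_k$.

These choices can be made by an algorithm. Condition (1) has a finite certificate: a finite index subgroup, a finite special cube complex, and Tietze transformations between presentations of the subgroup and of the fundamental group of the complex. We search simultaneously through the candidates $\Theta_k$ satisfying (3) and the first part of (2), and through the certificates. The search ends by the preceding paragraph. The word problem is uniformly solvable for finitely presented residually finite groups, so $Q_k$ can then be found by a search too.

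A word of length at most $k$ is trivial in $\Gamma$ if and only if it is trivial in $Q_k$. Indeed, $Q_k$ is a quotient of $\Gamma$, and such a word that is trivial in $Q_k$ is already trivial in $\Gamma_k$. So $\Gamma$ is residually finite and has solvable word problem.

Suppose $f$ is a coarse embedding of $\Gamma$ into Hilbert space. Restrict it to $\Theta_k$ using (S1). By Lemma \ref{gap}, for at least half of the triples $(x,g,h)$ the distance $\|f(x,g)-f(x,h)\|$ is bounded independently of $k$. For these triples, $(x,g)$ and $(x,h)$ are at distance at most some fixed $R$ in $\Gamma$. Given $(x,g)$, the number of such $h$ is at most the cardinality of a ball of radius $R$. This is impossible, since $|C_{q_k}|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Gamma$ from Theorem \ref{rf} and $G=G(\Gamma^+)$ from the proof of Theorem \ref{force}. If $G$ were finitely embeddable, then $\Gamma$ would be a subgroup of a coarsely embeddable group. It would then be coarsely embeddable itself.
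\end{proof}

We remark that $G$ acts faithfully by deck transformations on the universal cover of a closed analytic $4$-manifold. So countable groups of analytic diffeomorphisms of connected manifolds need not be finitely embeddable, which answers two further questions of \cite[Section 5]{WY} as stated. This argument says nothing about diffeomorphisms of compact manifolds.

\section{Finite part of K-theory for the example}

In this section we prove Theorem \ref{bc} by standard permanence arguments. All crossed products are maximal.

Call a separable $G$-$C^*$-algebra \emph{weakly contractible} if it is $KK^F$-equivalent to zero for every finite subgroup $F$. Let $\mathcal V$ be the class of countable groups $G$ such that $K_*(D\rtimes G)=0$ for all weakly contractible $D$. By Meyer and Nest \cite{MN}, the assembly map belongs to a long exact sequence whose third term is $K_*(D\rtimes G)$ for a weakly contractible $D$. So it is an isomorphism for $G\in\mathcal V$.

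\begin{lem}\label{perm}
(1) $\mathcal V$ is closed under direct limits of sequences of surjections.

\noindent (2) Let $p:G\to Q$ be a surjection with $Q$ a-T-menable. If $p^{-1}(F)\in\mathcal V$ for every finite subgroup $F$ of $Q$, then $G\in\mathcal V$.
\end{lem}

\begin{proof}
If $G=\varinjlim G_k$, then a weakly contractible $G$-algebra $D$ is weakly contractible for each $G_k$. Also $D\rtimes G=\varinjlim D\rtimes G_k$. Continuity of K-theory gives (1).

For (2), put $N=\ker p$. The Packer--Raeburn stabilization $D'$ of $D\rtimes N$ has an action of $Q$ such that $D'\rtimes Q'$ is Morita equivalent to $D\rtimes p^{-1}(Q')$ for each subgroup $Q'$. Thus $K_*(D'\rtimes F)=0$ for all finite $F$. By the going-down principle \cite{CEO}, the topological K-theory of $Q$ with coefficients in $D'$ vanishes. The maximal assembly map with coefficients is an isomorphism for a-T-menable groups \cite{HK}. Hence $K_*(D\rtimes G)=K_*(D'\rtimes Q)=0$.
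\end{proof}

Finite groups lie in $\mathcal V$. By (2), so do amenable groups. By (2) again, so does any countable extension with amenable kernel and a-T-menable quotient.

\begin{proof}[Proof of Theorem \ref{bc}]
Our group is $G=B\rtimes\widetilde Q$, where $B=\Delta(\Gamma^+)^{(Y)}$ and $\Gamma=\varinjlim\Gamma_k$ is as in Theorem \ref{rf}. Let $\Gamma_k$ act on $\Gamma$ by left translation, and put
$$B_k=\Delta\bigl(A^{(\Gamma)}\rtimes\Gamma_k\bigr)^{(Y)}.$$
Then $B=\varinjlim B_k$. The surjection $B_k\to\Delta(\Gamma_k)^{(Y)}$ has locally finite kernel. Its target is a-T-menable by Lemma \ref{delta}(1), because this property passes to finite products, directed unions, and extensions with amenable quotient \cite{CCJJV}. Hence $B_k\in\mathcal V$, and $B\in\mathcal V$ by Lemma \ref{perm}(1).

Since $\widetilde Q$ is torsion free and a-T-menable, Lemma \ref{perm}(2) gives $G\in\mathcal V$. So the assembly map for $G$ is an isomorphism. Its injectivity implies Conjecture 1.1, as shown in \cite[Section 3]{WY}.
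\end{proof}

\section{Appendix}

Here we prove Lemma \ref{label}. The use of the Lov\'asz local lemma is Osajda's \cite{O1}. We give the details because we need the labelling to be computable.

\begin{proof}[Proof of Lemma \ref{label}]
Choose primes $p_k$ successively so that the numbers
$$\ell_k=\lfloor(\mathrm{girth}(C_{p_k})-1)/6\rfloor$$
are positive and strictly increasing. By the girth estimate, there is a constant $K$ such that $Z_k$ has at most $K^{\ell_k}$ reduced paths of length $\ell_k$. Fix an integer $M>\max(K^4,200K)$. The label of an edge will have three coordinates.

The first coordinate is a proper edge colouring with seven colours. It ensures that reduced paths have reduced labels. It also ensures that two distinct paths with the same label use different edges at each position.

Choose the second coordinates independently and uniformly in $\{1,\dots,M\}$. Consider two distinct reduced paths of length $\ell_k$ in $Z_k$ that agree in orientations and first coordinates. Agreement of the second coordinates imposes $\ell_k$ equalities, each between two distinct variables. Both paths are simple, so each variable occurs at most twice. Hence at least $\ell_k/2$ of the equalities are independent. The probability that some pair agrees is at most $K^{2\ell_k}M^{-\ell_k/2}<1$. So we can arrange that none does.

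Choose the third coordinates by induction on $k$, again uniformly in $\{1,\dots,M\}$. For $j<k$, call a reduced path of length $\ell_j$ in $Z_k$ bad if its sequence of third coordinates occurs along a reduced path in $Z_j$. This has probability at most $(K/M)^{\ell_j}$. Give a path of length $\ell$ the weight $100^{-\ell}$. An edge lies on at most $\ell3^\ell$ reduced paths of length $\ell$, and
$$\prod_{\ell\geq1}(1-100^{-\ell})^{\ell3^\ell}\geq1-\sum_{\ell\geq1}\ell\,(0.03)^\ell\geq\frac12.$$
Since $(K/M)^\ell\leq100^{-\ell}2^{-\ell}$, the local lemma gives a choice with no bad path. A common label of length $\min(\ell_j,\ell_k)$ in $Z_j$ and $Z_k$ is now excluded for all $j\neq k$. This proves (2).

At each stage a suitable choice exists, whatever the earlier choices were. So it can be found by a finite search.
\end{proof}

\end{document}
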